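# Dimension-free stability for the Hausdorff–Young inequality, the entropic uncertainty principle and the entropy power inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the deficit in the sharp Hausdorff–Young inequality on $\mathbb R^n$ is at least $c(p-1)(2-p)$ times the squared distance to the Gaussians, where $c$ is absolute and effectively computable. The dependence on $p$ and $n$ is optimal. Letting $p\to2$ gives sharp dimension-free stability for the Hirschman–Beckner entropic uncertainty principle. The same scheme gives sharp dimension-free stability for the entropy power inequality, for arbitrary densities of finite entropy.

## 1. Introduction

Carlen [Ca] proposed combining duality, quantitative convexity and monotone flows to prove stability inequalities with computable constants. He also explained why such constants matter: unless one knows how a stability constant depends on the exponent, one cannot pass to the logarithmic endpoint. For the Sobolev and Hardy–Littlewood–Sobolev inequalities, constants with optimal dimensional dependence have since been found by Dolbeault, Esteban, Figalli, Frank and Loss [DEFFL] and by Chen, Lu and Tang [CLT]. We carry out the program for the Fourier transform and for two basic entropy inequalities.

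Let $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$, $1<p<2$, $q=p/(p-1)$ and $A_p=(p^{1/p}/q^{1/q})^{1/2}$. The Babenko–Beckner inequality [Be] states that
$$R(f):=\frac{\|\hat f\|_q}{A_p^n\|f\|_p}\le1 .$$
By Lieb [Li], the extremizers are the nonzero elements of
$$\mathcal G=\{a\,e^{-x\cdot Mx+b\cdot x}:\ a\in\mathbb C,\ b\in\mathbb C^n,\ M\text{ real positive definite}\}.$$
Write $\operatorname{dist}_p(f)=\inf_{G\in\mathcal G}\|f-G\|_p$, and $h(\mu)=-\int\mu\log\mu$. "Finite entropy" means that this integral converges absolutely.

### Best previous results

* **Hausdorff–Young.** Christ [Ch] proved $1-R(f)\ge c(p,n)\operatorname{dist}_p(f)^2/\|f\|_p^2$. His proof uses additive combinatorics and compactness, and gives no lower bound for $c(p,n)$. Gonçalves, Negro and Oliveira e Silva [GNO] recently recorded a constructive version as open. For Brascamp–Lieb inequalities, Ammari [Am] has proved sharp stability with constants that depend on the datum.
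* **Entropic uncertainty.** Kim [Ki] discussed the heuristic limit $p\to2$ of Christ's theorem and proved instability results in other norms. I know of no general quantitative stability theorem, even for $n=1$.
* **Entropy power.** The stability problem goes back to Carlen and Soffer [CS]. Quantitative results assume, for example, a spectral gap or log-concavity [BBN, CFP, EM]. In general, stability fails in relative entropy and in quadratic Wasserstein distance [CFP]. For arbitrary densities, El Fartass, Gavalakis and Kontoyiannis [EGK] recently proved qualitative $L^1$ stability in fixed dimension, without a rate.

### New results

We measure closeness to $\mathcal G$ by duality:
$$B(f)=1-\sup_{0\ne G\in\mathcal G}\frac{|\int f\bar G|}{\|f\|_p\|G\|_q}.$$

**Theorem 1.** *There is an absolute constant $c>0$ such that for all $n\ge1$, $1<p<2$ and $0\neq f\in L^p(\mathbb R^n;\mathbb C)$,*
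$$1-R(f)\ \ge\ c\,(2-p)\min\{B(f),\,p-1\}\ \ge\ \frac c2\,(p-1)(2-p)\,\frac{\operatorname{dist}_p(f)^2}{\|f\|_p^2}.$$

**Theorem 2.** *There is an absolute constant $c>0$ such that, if $f\in L^2(\mathbb R^n)$, $\|f\|_2=1$, and $|f|^2$, $|\hat f|^2$ have finite entropy, then*
$$h(|f|^2)+h(|\hat f|^2)-n\log\frac e2\ \ge\ c\,\operatorname{dist}_2(f)^2 .$$

**Theorem 3.** *For $0<\lambda<1$ there is $c_\lambda>0$, independent of $n$, with the following property. If $X_1,X_2$ are independent random vectors in $\mathbb R^n$ with densities $\mu_1,\mu_2$ of finite entropy, then*
$$h(\sqrt\lambda X_1+\sqrt{1-\lambda}X_2)-\lambda h(X_1)-(1-\lambda)h(X_2)\ \ge\ c_\lambda\inf_{a_1,a_2,\Sigma}\sum_{i=1}^2\big\|\sqrt{\mu_i}-\sqrt{g_{a_i,\Sigma}}\big\|_2^2,$$
*where $g_{a,\Sigma}$ is the Gaussian density with mean $a$ and covariance $\Sigma$.*

All constants are effective. They come from finitely many elementary estimates, and none is obtained by compactness. I have not computed their numerical values, which would be very small.

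The power 2 of the distance is optimal in all three theorems, and the factor $(p-1)(2-p)$ is optimal in every dimension (Section 8). Theorem 1 also gives dimension-free stability for the sharp Young inequality with exponents $p_j\in(1,2)$, $\sum1/p_j=2$, because $|f_1*f_2*f_3(0)|\le\prod\|\hat f_j\|_{p_j'}$.

### Method

We use a flow to reduce to a local inequality, as in [Ca, Section 4] and [DEFFL]. The natural heat flow is not monotone for Hausdorff–Young [BBC]. Instead, we observe that $R^p$ is a submartingale along Eldan's stochastic localization [El], and we stop the process when it first comes close to $\mathcal G$. The expectation of this submartingale is the monotone Gabor-transform quantity of Qiu and Xiong [QX], which is related to Janson's flow [Ja]. Optional stopping is what turns it into a stability statement.

The local inequality has the form introduced by Bianchi and Egnell [BE], and as in [Ch, DEFFL] we split the perturbation according to its size. The main work is to make the estimate uniform in $n$ and at both endpoints of $p$.

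## 2. Preliminaries

Until Section 7, $C$ and $c$ denote positive absolute constants. Put
$$\sigma=p-1=\frac1{q-1},\qquad \rho=\sqrt\sigma,\qquad \kappa=2-p=1-\sigma .$$

### 2.1 The functional $B$

Both $R$ and $B$ are continuous on $L^p\setminus\{0\}$. They are invariant under scalar multiplication, modulation and affine changes of variable, and $B=0$ on $\mathcal G\setminus\{0\}$. Write $z^{\langle s\rangle}=|z|^{s-1}z$. For $s>0$ this map preserves $\mathcal G$.

**Lemma 4.** *Let $\|f\|_p=1$. Then $B(f)\ge\frac\sigma2\operatorname{dist}_p(f)^2$ and $B(f)\ge\frac\sigma4\operatorname{dist}_2(f^{\langle p/2\rangle})^2$. If $B(f)<1$, the supremum defining $B(f)$ is attained.*

*Proof.* Let $G\in\mathcal G$, $\|G\|_q=1$, $m=\int f\bar G$ and $f_1=mG^{\langle q-1\rangle}$. The $(p-1)$-convexity of the squared $L^p$ norm [BCL, Ca] says that
$$\|f\|_p^2\ge\|f_1\|_p^2+2\|f_1\|_p^{2-p}\,\Re\!\int(f-f_1)\overline{f_1^{\langle p-1\rangle}}+\sigma\|f-f_1\|_p^2 .$$
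The middle term vanishes. Hence $2(1-|m|)\ge1-|m|^2\ge\sigma\operatorname{dist}_p(f)^2$.

For the second bound, integrate the pointwise inequality
$$\tfrac1p|f|^p+\tfrac1q|G|^q-\Re f\bar G\ge\tfrac1{2q}\big|f^{\langle p/2\rangle}-G^{\langle q/2\rangle}\big|^2$$
and use $1/q\ge\sigma/2$. Both sides of this inequality are affine in the cosine of the angle between $f$ and $G$. For cosine $-1$ it follows from $1/p\ge1/q$. For cosine $1$ it follows from the weighted AM–GM inequality $|fG|\le(1-\frac2q)|f|^p+\frac2q|f|^{p/2}|G|^{q/2}$.

Finally, $L^q$-normalized Gaussians whose parameters leave every compact set tend weakly to zero, also when $q=2$. Indeed, along a subsequence one of three things happens: an eigenvalue of $M$ tends to infinity, and the mass concentrates on slabs of vanishing width; or $M$ is bounded and $\det M\to0$, and the sup norm tends to zero; or $M$ converges to a positive definite matrix and the center or frequency escapes. So a maximizing sequence has a convergent subsequence. ∎

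Since $\operatorname{dist}_p(f)\le\|f\|_p$, Lemma 4 gives the second inequality of Theorem 1.

### 2.2 Gaussian space

Let $g$ be the standard Gaussian density, $d\gamma=g\,dx$ and $E=\int\cdot\,d\gamma$. Norms of functions on Gaussian space are taken with respect to $\gamma$. Let $P_j$ be the projection onto Hermite polynomials of degree $j$, and put $N=\sum jP_j$ and $z^N=\sum z^jP_j$. Nelson's theorem [Ne] states that
$$\|t^Nw\|_b\le\|w\|_a\qquad\text{if }1<a\le b\text{ and }0\le t\le\sqrt{(a-1)/(b-1)} .$$

Put $T=(i\rho)^N$. If $f=Fg^{1/p}$, then $\hat f(\xi)=\widehat{g^{1/p}}(\xi)\,(TF)(-2\pi\sqrt{pq}\,\xi)$, as one checks on $F=e^{a\cdot x-|a|^2/2}$. Thus, as in [Be],
$$R(f)=\|TF\|_q/\|F\|_p,$$
and Beckner's inequality says that $T:L^p(\gamma)\to L^q(\gamma)$ is a contraction.

### 2.3 Taylor remainders

For $s\in\{p,q\}$ and $z\in\mathbb C$ let
$$\phi_s(z)=\tfrac2s\big(|1+z|^s-1-s\Re z\big),\qquad Q_s(z)=(s-1)(\Re z)^2+(\Im z)^2 .$$
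Taylor's formula gives
$$\phi_s(z)=2\int_0^1(1-t)|1+tz|^{s-2}\Big[(s-1)|z|^2+(2-s)\frac{(\Im z)^2}{|1+tz|^2}\Big]dt,$$
and the fraction lies in $[0,|z|^2]$. We read off the following bounds.
$$\phi_p(z)\ge\sigma(1+|z|)^{p-2}|z|^2,\qquad \phi_q(z)\le\sigma^{-1}(1+|z|)^{q-2}|z|^2. \tag{1}$$
$$\phi_p(z)\ge(1+|z|)^{-3}Q_p(z),\qquad \phi_p(z)\ge|z|\big((1+|z|/2)^\sigma-1\big). \tag{2}$$
$$\phi_q(z)\le Q_q(z)+C\sigma^{-2}|z|^3\qquad\text{if }|z|\le\sigma/2. \tag{3}$$
For the second bound in (2), integrate only over $t\le1/2$. If $\kappa\le1/2$, then also, for $s=p,q$,
$$c\le\frac{\phi_s(z)}{(1+|z|)^{s-2}|z|^2}\le C\quad(z\ne0),\qquad |\phi_s(z)-Q_s(z)|\le C\kappa|z|^3\quad(|z|\le\tfrac12). \tag{4}$$

## 3. From local to global stability

The following local inequality is proved in Sections 4 and 5.

**Proposition 5.** *There are absolute constants $\varepsilon_0,c_0\in(0,1)$ with the following property. Let $u\in L^p(\gamma)$ satisfy*
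$$P_0u=P_1u=0,\qquad P_2\Re u=0,\qquad D:=E\phi_p(u)\le\varepsilon_0\sigma .$$
*Then $v=Tu$ satisfies $E\phi_q(v)\le(1-c_0\kappa)D$.*

**Corollary 6.** *If $B(f)\le\beta:=\varepsilon_0\sigma/8$, then $1-R(f)\ge\frac14c_0\kappa B(f)$.*

*Proof.* By Lemma 4 and the symmetries, we may assume that the maximizing Gaussian is $g^{1/q}$ and that $f=(1+u)g^{1/p}$ with $Eu=0$.

Let $P$ be a complex linear form or a real Hermite polynomial of degree 2. The competitors $g^{1/q}e^{t\bar P}$, for small real $t$, have $L^q$ norm $1+O(t^2)$. So maximality gives $\Re E[uP]=0$. These are the orthogonality conditions of Proposition 5.

We have $(1-B(f))^{-1}=\|1+u\|_p=(1+\frac p2D)^{1/p}$, which lies between $(1+D)^{1/2}$ and $1+D$. Therefore $B(f)\le D\le8B(f)$. Similarly $\|1+v\|_q^2\le1+E\phi_q(v)$. Hence
$$R(f)^2\le\frac{1+(1-c_0\kappa)D}{1+D}\le1-\tfrac12c_0\kappa B(f).\qquad∎$$

The next lemma is a form of the monotonicity in [QX]. We give a short proof by the Minkowski-inequality argument of [Be, Li].

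**Lemma 7.** *Let $f\in C_c^\infty(\mathbb R^n)$, let $k\in\mathcal G$ have $\|k\|_p=1$, and put $k_y=k(\cdot-y)$. Then*
$$\|\hat f\|_q^p\le\int\|\widehat{fk_y}\|_q^p\,dy .$$

*Proof.* Let $\Phi(y,\xi)=\widehat{fk_y}(\xi)$. Its Fourier transform in $y$, at frequency $\omega$, is $\hat f(\xi+\omega)\hat k(-\omega)$. Apply Beckner's inequality in $y$, and then Minkowski's inequality, using $q\ge p$:
$$\|\hat f\|_q\|\hat k\|_q\le A_p^n\big\|\,\|\Phi\|_{L^p(dy)}\big\|_{L^q(d\xi)}\le A_p^n\big\|\,\|\Phi\|_{L^q(d\xi)}\big\|_{L^p(dy)} .$$
Since $\|\hat k\|_q=A_p^n$, the claim follows. ∎

**Proof of Theorem 1.** By continuity we may assume $f\in C_c^\infty$ and $\|f\|_p=1$. Let $X$ have density $|f|^p$, let $W$ be an independent Brownian motion, and put $Y_t=tX+W_t$. Let $(\mathcal F_t)$ be the filtration of $Y$. Define
$$f_t(x)=c_t\,f(x)\exp\Big(\frac{Y_t\cdot x-t|x|^2/2}{p}\Big),$$
with $c_t>0$ chosen so that $\|f_t\|_p=1$. The path $t\mapsto f_t$ is continuous in $L^p$, and $f_0=f$. By Bayes' formula, $|f_t|^p$ is the conditional density of $X$ given $\mathcal F_t$.

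Fix $s>0$, and let $k^p$ be the centered Gaussian density with covariance $I/s$. Given $\mathcal F_t$, the variable
$$y=(Y_{t+s}-Y_t)/s=X+(W_{t+s}-W_t)/s$$
has density $\|f_tk_y\|_p^p$, and $f_{t+s}=f_tk_y/\|f_tk_y\|_p$. So Lemma 7 gives
$$\mathbb E\big[R(f_{t+s})^p\mid\mathcal F_t\big]\ge R(f_t)^p .$$
Thus $R(f_t)^p$ is a bounded continuous submartingale.

After the substitution $x=Y_t/t+z/\sqrt t$, the function $f_t$ becomes a multiple of $f(Y_t/t+z/\sqrt t)\,e^{-|z|^2/2p}$. Almost surely, this converges in $L^p$ as $t\to\infty$ to $f(X)e^{-|z|^2/2p}$, and $f(X)\neq0$. Hence $B(f_t)\to0$.

The stopping time $\tau=\inf\{t:B(f_t)\le\beta\}$ is therefore almost surely finite. By continuity, $B(f_\tau)=\min\{B(f),\beta\}$. Optional stopping and Corollary 6 give
$$2(1-R(f))\ge1-R(f)^p\ge\mathbb E\big[1-R(f_\tau)^p\big]\ge\tfrac14c_0\kappa\min\{B(f),\beta\}.\qquad∎$$

## 4. Proposition 5 for $p$ near 2

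Here every error must be small compared with $\kappa D$. We use a variant of Feissner's inequality [Fe].

**Lemma 8.** *Let $V\ge0$, $Ee^V\le2$ and $r\ge10$. If $w$ is a polynomial of degree at most $r$ with $Ew=0$, then $E[V^2e^{V/r}|w|^2]\le C\|Nw\|_2^2$.*

*Proof.* Nelson's theorem gives $\|P_{\le s/4}w\|_4^2\le3^{s/4}\|w\|_2^2$, and $\gamma(V>s)\le2e^{-s}$. By Cauchy–Schwarz,
$$E[|w|^2;V>s]\le2\|P_{>s/4}w\|_2^2+Ce^{-s/5}\|w\|_2^2 .$$
Integrate against $\psi'(s)\,ds$, where $\psi(s)=s^2e^{s/r}$. The result is at most $2\sum_j\psi(4j)\|P_jw\|_2^2+C\|w\|_2^2\le C\|Nw\|_2^2$. ∎

Let $\eta\le1/100$ be a small absolute constant, fixed at the end of this section. The constants $C,c$ in this section do not depend on it. Assume
$$\kappa\le\eta,\qquad D\le\eta^4e^{-2/\eta}.$$
Put $\Delta=D-E\phi_q(v)$. We must show $\Delta\ge c\kappa D$, so we may assume $\Delta\le\kappa D$. Beckner's inequality for $1+u$ gives $E\phi_q(v)\le CD$.

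**Step 1: a quadratic form.** Let $S=\{|u|>\eta\}$, $S'=\{|v|>\eta\}$, $a=u1_{S^c}$ and $b=u1_S$. Define weights $U\le1\le U'$ by
$$U=\sigma(1+|u|)^{p-2}\ \text{ on }S,\qquad U'=\sigma^{-1}(1+|v|)^{q-2}\ \text{ on }S',$$
and set them equal to 1 elsewhere. Let $r=p/\kappa=q/(q-2)$, so that $1\le r\kappa\le2$. By (4),
$$cD\le E[U|u|^2]\le CD,\qquad E[U'|v|^2]\le CD,\qquad E[U^{-r};S]+E[U'^{\,r};S']\le C\eta^{-2}D. \tag{5}$$
Consider the Hermitian form $\mathcal H(w)=E[U|w|^2]-E[U'|Tw|^2]$. Using (1) on $S$ and $S'$, and (4) on their complements, we get
$$\Delta\ge\mathcal H(u)-\kappa\big(\|\Re a\|_2^2+\|\Re v\|_2^2\big)-C\kappa\eta D. \tag{6}$$
In particular $\mathcal H(u)\le C\kappa D$.

**Step 2: large values carry little mass.** For $0\le\theta\le\kappa/\eta$ put $U_\theta=U/(1+\theta1_S)$ and $U'_\theta=U'(1+\theta1_{S'})$. Since $(1+\theta)^r\le e^{2/\eta}$, (5) shows that $EU_\theta^{-r}$ and $E(U'_\theta)^{r}$ are at most $1+C\eta^2\le2$.

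Hölder's inequality gives
$$E[U_\theta'|Tw|^2]\le\|U'_\theta\|_r\|Tw\|_q^2,\qquad \|w\|_p^2\le\|U_\theta^{-1}\|_r\,E[U_\theta|w|^2].$$
Combining these with Beckner's inequality, we obtain
$$E[U'_\theta|Tw|^2]\le(1+C\kappa\eta)\,E[U_\theta|w|^2]$$
whenever the right side is finite. The case $\theta=0$ shows that $\mathcal H$ is finite on such $w$, and that
$$\mathcal H(w)\ge-C\kappa\eta\,E[U|w|^2]. \tag{7}$$
The case $\theta=\kappa/\eta\le 1$, $w=u$, together with $\mathcal H(u)\le C\kappa D$, shows that
$$m:=E[U|u|^2;S]+E[U'|v|^2;S']\le C\eta D. \tag{8}$$
Consequently $\|b\|_p^2\le C\eta D$ and $\|a\|_2^2\ge cD$.

**Step 3: high degrees carry little mass.** Let $\tilde u=\rho^Nu$, so that $v=i^N\tilde u$. By Nelson's theorem, $\|\tilde u-\rho^Na\|_2\le\|b\|_p\le C\sqrt{\eta D}$. Also
$$\|\tilde u\|_2^2=\|v\|_2^2\ge E[U|u|^2]-\mathcal H(u)-m\ge\|a\|_2^2-C\eta D .$$
Hence $\|a-\rho^Na\|_2^2\le\|a\|_2^2-\|\rho^Na\|_2^2\le C\eta^{1/2}D$.

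Let $J=1/(10\kappa)$. Since $1-\rho^j\ge c$ for $j>J$, it follows that
$$\|a-\tilde u\|_2+\|P_{>J}\tilde u\|_2\le C\eta^{1/4}\sqrt D .$$
Write $u_j=P_ju$. For $j\le J$ we have $\|P_j\tilde u\|_2\le\|u_j\|_2\le2\|P_j\tilde u\|_2$. Both $P_2\tilde u$ and $P_2v$ are purely imaginary. Therefore
$$cD\le\sum_{2\le j\le J}\|u_j\|_2^2\le CD,\qquad \|\Re a\|_2^2+\|\Re v\|_2^2\le2\sum_{3\le j\le J}\|u_j\|_2^2+C\eta^{1/4}D. \tag{9}$$

**Step 4: completing the square.** Let $w=\sum_{2\le j\le J}\frac2ju_j$. Then $\|NTw\|_2\le\|Nw\|_2\le C\sqrt D$. By (7) applied to $u-w$,
$$\mathcal H(u)\ge2\Re\mathcal H(u,w)-\mathcal H(w)-C\kappa\eta D .$$
Below, sums run over $2\le j\le J$. Since $U\le1\le U'$, we have $\mathcal H(w)\le\sum\frac4{j^2}(1-\sigma^j)\|u_j\|_2^2$. Moreover
$$\mathcal H(u,w)=\sum\tfrac2j(1-\sigma^j)\|u_j\|_2^2-E[(1-U)u\bar w]-E[(U'-1)v\overline{Tw}].$$

Write $U=e^{-V/r}$. Then $Ee^V\le2$ and $U^{-1/2}(1-U)\le r^{-1}Ve^{V/2r}$. By Cauchy–Schwarz, (8) and Lemma 8,
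$$|E[(1-U)u\bar w]|\le\sqrt m\;r^{-1}\|Ve^{V/2r}w\|_2\le C\kappa\eta^{1/2}D .$$
The term containing $U'$ is bounded in the same way, by writing $U'=e^{V'/r}$ and applying Lemma 8 to $Tw$.

For $j\le J$ we have $1-\sigma^j\ge0.95\,\kappa j$. Thus
$$\mathcal H(u)\ge\kappa\sum3.8\,(1-\tfrac1j)\|u_j\|_2^2-C\kappa\eta^{1/2}D .$$
The coefficient is $1.9$ for $j=2$ and exceeds $2.5$ for $j\ge3$. By (6) and (9),
$$\Delta\ge\tfrac\kappa2\sum\|u_j\|_2^2-C\kappa\eta^{1/4}D\ge(c-C\eta^{1/4})\kappa D .$$
Fix $\eta$ small enough and call this value $\kappa_0$. This proves Proposition 5 for $\kappa\le\kappa_0$.

## 5. Proposition 5 for $\kappa\ge\kappa_0$

Now the issue is uniformity as $\sigma\to0$.

**Lemma 9.** *For $2\le l,m\le q$ and $l'=l/(l-1)$, we have $\|P_{\ge2}Tw\|_m\le3\sigma lm\|w\|_{l'}$.*

*Proof.* Put $\theta=\sigma(l-1)(m-1)$ and factor
$$T=(m-1)^{-N/2}(i\sqrt\theta)^N(l-1)^{-N/2}.$$
By Nelson's theorem the outer factors are contractions $L^{l'}\to L^2$ and $L^2\to L^m$. If $\theta\le1$, this gives $\|P_{\ge2}T\|_{l'\to m}\le\theta$. If $\theta>1$, it gives $\|P_0T\|_{l'\to m}\le1$ and $\|P_1T\|_{l'\to m}\le\sqrt\theta$, while $\|T\|_{l'\to m}\le1$ by Beckner's inequality. ∎

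Write $D=\sigma\varepsilon^2$, where $\varepsilon>0$ is smaller than a suitable absolute constant. In this section put
$$\eta=\varepsilon^{\kappa_0/4},\qquad m_0=\min\{q,4\},\qquad a=u1_{\{|u|\le\eta\}},\qquad b=u-a.$$
Note that $m_0-2\ge\kappa_0$ and $1-2/m_0\ge\kappa_0/2$. By (2), $EQ_p(a)\le(1+\eta)^3D$, so $\|a\|_2\le C\varepsilon$.

**Step 1: moments of $v$.** On $\{|u|>\eta\}$ define
$$\Lambda=\log(1+|u|/2)\ge\eta/3,\qquad \ell=\min\{q,\max\{4,\lceil\Lambda\rceil\}\}.$$
We claim that $\ell|u|^{\ell'}\le C\phi_p(u)/(\sigma\eta)$. Indeed, $|u|^{\ell'}\le2|u|e^{\Lambda/(\ell-1)}$, and $\phi_p(u)\ge|u|(e^{\sigma\Lambda}-1)$ by (2). If $\Lambda\le\ell$, the claim follows from $e^{\Lambda/(\ell-1)}\le e^2$ and $\ell\le C\Lambda/\eta$. Otherwise $\ell=q\le2/\sigma$, $1/(\ell-1)=\sigma$ and $\sigma\Lambda>1$, and it follows again.

For each of the finitely many values $l$ of $\ell$, put $b_l=b1_{\{\ell=l\}}$ and $d_l=E\phi_p(b_l)/\sigma$. Then $l\ge m_0$ and $\sum d_l\le\varepsilon^2$. The claim gives $l\|b_l\|_{l'}\le C\eta^{-1}d_l^{1-1/l}$. By distinguishing whether or not $d_l\ge\varepsilon^2e^{-l}$, we find
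$$d_l^{1-1/l}\le e\,\varepsilon^{-2/l}(d_l+\varepsilon^2e^{-l}).$$
Hence $\sum_l l\|b_l\|_{l'}\le C\eta^{-1}\varepsilon^{2-2/m_0}\le C\eta\varepsilon$.

Apply Lemma 9 to each $b_l$, and to $a$ with $l=2$. Since $v=P_{\ge2}Tu$, we obtain
$$\|P_{\ge2}Tb\|_2\le C\sigma\eta\varepsilon,\qquad \|v\|_m\le C\sigma m\varepsilon\quad(2\le m\le q). \tag{10}$$

**Step 2: the remainder.** We show that
$$E\phi_q(v)\le EQ_q(v)+C\eta D. \tag{11}$$
On $\{|v|\le\eta\sigma\}$, the error is at most $C\eta\sigma^{-1}\|v\|_2^2\le C\eta D$, by (3) and (10). On the complement, (1) gives
$$\phi_q(v)\le C\sigma^{-1}(\eta\sigma)^{2-m_0}|v|^{m_0}(1+|v|)^{q-m_0}.$$
Write $q-m_0=k+\alpha$ with $k$ an integer and $0\le\alpha<1$. Then
$$(1+|v|)^{q-m_0}\le(1+|v|^\alpha)\sum_{j=0}^k\frac{q^j}{j!}|v|^j.$$
By (10) and $q\sigma\le2$, for small $\varepsilon$ we have $\|v\|_q\le1$ and
$$E\big[|v|^{m_0}(1+|v|)^{q-m_0}\big]\le2\sum_{j\ge0}\frac{q^j}{j!}\big(C\sigma\varepsilon(j+5)\big)^{m_0+j}\le C(\sigma\varepsilon)^{m_0}.$$
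So the complement contributes at most $CD(\varepsilon/\eta)^{m_0-2}\le C\eta D$. This proves (11).

**Step 3: the spectral gap.** Let $\Pi w=P_{\ge3}w+iP_2\Im w$, so that $v=T\Pi a+T\Pi b$. If $x,y$ are real and lie in the range of $P_j$, then $EQ_p(x+iy)=\sigma\|x\|_2^2+\|y\|_2^2$, while
$$EQ_q(T(x+iy))=\begin{cases}\sigma^{j-1}\|x\|_2^2+\sigma^j\|y\|_2^2,&j\text{ even},\\ \sigma^{j}\|x\|_2^2+\sigma^{j-1}\|y\|_2^2,&j\text{ odd}.\end{cases}$$
Thus $EQ_q(T\Pi a)\le\sigma^2EQ_p(a)\le\sigma^2(1+\eta)^3D$. By (10),
$$EQ_q(T\Pi b)\le\sigma^{-1}\|P_{\ge2}Tb\|_2^2\le C\eta^2D.$$
With (11) this gives $E\phi_q(v)\le(\sigma^2+C\eta)D$. The right side is at most $(1-\kappa/2)D$ once $C\eta\le\kappa_0/2$. This completes the proofs of Proposition 5 and Theorem 1. ∎

## 6. Proof of Theorem 2

Fix $K\ge1$. For small $t>0$ let $p=2/(1+t)$ and
$$\varphi_t=f\min\{|f|,K\}^t,\qquad \psi_t=\hat f\min\{|\hat f|,K\}^t .$$
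Both functions lie in $L^2$ and have $L^p$ norm at most 1. By dominated convergence, $\varphi_t^{\langle p/2\rangle}\to f$ in $L^2$ as $t\to0$. Also $\sigma\kappa=2t+o(t)$ and $A_p^n=1-\frac{nt}2\log\frac e2+o(t)$. Theorem 1 and the second bound of Lemma 4 therefore give
$$\Re\int\hat\varphi_t\bar\psi_t\le A_p^nR(\varphi_t)\le1-\frac{nt}2\log\frac e2-c\,t\operatorname{dist}_2(f)^2+o(t).$$

For $0<x\le K$ and $t\le1$ we have $|x^t-1|\le K\min\{1,t|\log x|\}$. Since the entropies are finite, dominated convergence gives $\|\varphi_t-f\|_2^2=o(t)$ and $\|\psi_t-\hat f\|_2^2=o(t)$. Expanding around $(f,\hat f)$ and using Plancherel's theorem, we get
$$\Re\int\hat\varphi_t\bar\psi_t=1+t\int|f|^2\log\min\{|f|,K\}+t\int|\hat f|^2\log\min\{|\hat f|,K\}+o(t).$$
Compare the coefficients of $t$, and then let $K\to\infty$. ∎

## 7. Proof of Theorem 3

In this section constants depend only on $\lambda$. Put $\lambda_1=\lambda$, $\lambda_2=1-\lambda$, $\tau_i=\sqrt{\lambda_i}$ and $Z=\tau_1X_1+\tau_2X_2$. Let $\delta$ be the left side of Theorem 3, and let $d^2\le4$ be the infimum on the right. We use the entropy power inequality $\delta\ge0$, which holds for all densities of finite entropy (see [EGK]). We may assume $h(Z)<\infty$. Independent standard Gaussian vectors are denoted by $\Gamma,\Gamma_1,\Gamma_2$.

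### 7.1 Reductions

Let $A_i$ be Borel sets, $I_i=1_{A_i}(X_i)$ and $m_i=\mathbb P(X_i\in A_i)<1$. Let $X_i'$ be $X_i$ conditioned on $I_i=0$. Write $H$ for discrete entropy and $I(\cdot\,;\cdot)$ for mutual information. Then $h(X_i)=h(X_i\mid I_i)+H(I_i)$. Since $I_1,I_2$ are independent, $h(Z)\ge h(Z\mid I_1,I_2)+\sum_iI(Z;I_i)$. Discarding three nonnegative conditional deficits, we obtain
$$\delta(X_1,X_2)\ge(1-m_1)(1-m_2)\,\delta(X_1',X_2')+\sum_i\big[I(Z;I_i)-\lambda_iH(I_i)\big]. \tag{12}$$
Taking $A_i=\{|x|>L\text{ or }\mu_i>L\}$ and $L\to\infty$ reduces the theorem to bounded, compactly supported densities.

Next let $X_i(t)=X_i+\sqrt t\,\Gamma_i$ and $Z(t)=\sum\tau_iX_i(t)$. The entropy power inequality for the conditional laws gives
$$\sum\lambda_ih(X_i\mid X_i(t))\le h(Z\mid X_1(t),X_2(t))\le h(Z\mid Z(t)).$$
Since $h(X\mid X(t))=h(X)+h(\sqrt t\,\Gamma)-h(X(t))$, this says $\delta(t)\le\delta(0)$. The distance $d(t)$ is continuous on $[0,\infty)$ and tends to 0. If $d(0)$ exceeds a given threshold, we can stop the flow when $d(t)$ equals that threshold. So it suffices to prove $\delta\ge c\varepsilon^2$ when the second moments are finite and $\varepsilon:=d>0$ is small.

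We may assume $\delta\le\varepsilon^2$. The notation $o(\cdot)$ refers to $\varepsilon\to0$, with an explicit rate depending only on $\lambda$.

As in Lemma 4, the infimum defining $d$ is attained. By symmetry we may take $a_i=0$ and $\Sigma=I$. Write $\mu_i=F_ig$ and $w_i=2(\sqrt{F_i}-1)$. Normalization and the first-order conditions give, in $L^2(\gamma)$,
$$\sum\|w_i\|_2^2=(4+o(1))\varepsilon^2,\qquad P_0w_i,\ P_1w_i,\ P_2(w_1+w_2)=o(\varepsilon). \tag{13}$$

The density of $Z$ with respect to $\gamma$ is $\zeta=F_1\star F_2$, where
$$(F_1\star F_2)(z)=\mathbb E[F_1(\Gamma_1)F_2(\Gamma_2)\mid\tau_1\Gamma_1+\tau_2\Gamma_2=z].$$
Note that $F\star1=\tau_1^NF$, $1\star F=\tau_2^NF$, and $\|F\star F'\|_r\le\|F\|_r\|F'\|_r$ for $r\ge1$. With $\chi(t)=(1+t)\log(1+t)-t$ we have
$$\delta=\sum\lambda_iE\chi(F_i-1)-E\chi(\zeta-1)+\tau_1\tau_2\,\mathbb EX_1\cdot\mathbb EX_2. \tag{14}$$

### 7.2 Removing two exceptional sets

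Data processing for the Hellinger distance gives $\|\sqrt\zeta-1\|_2\le\varepsilon$. So $S=\{\zeta>2\}$ satisfies $\mathbb P(Z\in S)\le C\varepsilon^2$. Let
$$s=\tfrac16\min\lambda_i,\qquad A_i=\{\tau_i^N1_S>1-3s\}.$$
Each $X_i$ is within $\varepsilon$ of $\gamma$ in total variation. Hence, if $m_i>0$,
$$\mathbb P(Z\in S\mid I_i=1)\ge1-4s\ge\lambda_i+2s.$$
It follows that $m_i\le C\varepsilon^2$. Also, $I(Z;I_i)$ is at least $m_i$ times the relative entropy of the law of $Z$ given $I_i=1$ with respect to the law of $Z$. Testing on the event $S$ gives
$$I(Z;I_i)\ge m_i\big((\lambda_i+2s)\log\varepsilon^{-2}-C\big).$$
On the other hand,
$$H(I_i)\le m_i\log(e/m_i)\le m_i\big((1+s)\log\varepsilon^{-2}+1\big)+\varepsilon^{2+2s}.$$
So (12) yields
$$\delta(X_1,X_2)\ge\tfrac12\delta(X_1',X_2')+s(m_1+m_2)\log(1/\varepsilon)-o(\varepsilon^2).$$

Thus $m_i=o(\varepsilon^2)$, and it suffices to prove $\delta(X_1',X_2')\ge c\varepsilon^2$. Replace $X_i$ by $X_i'$, keeping $\varepsilon$, $S$ and $A_i$ unchanged. This changes $w_i$ by $o(\varepsilon)$, so (13) and (14) still hold. In addition,
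$$F_i=0\text{ on }A_i,\qquad \{\zeta>3\}\subset S,\qquad E[\zeta;S]\le C\varepsilon^2. \tag{15}$$

Fix $K$ by $\log3/\log K=s^2$. Put
$$u_i=\min\{F_i,K\}-1,\qquad b_i=(F_i-K)_+,\qquad \zeta_0=(1+u_1)\star(1+u_2).$$
Let $\Theta(b)=\int_0^b\log(K+t)\,dt$ and $t_i=E\Theta(b_i)$. Then
$$E\chi(F_i-1)=E\chi(u_i)+t_i,\qquad Eb_i\le\min\{C\varepsilon^2,\ t_i/\log K\}.$$

### 7.3 The bounded part

Let $\Omega_i=\{|w_i|>\sqrt\varepsilon\}$ and $v_i=w_i1_{\Omega_i^c}$. We have $\gamma(\Omega_i)\le C\varepsilon$ and $|u_i|\le C|w_i|$, and $u_i=w_i+w_i^2/4$ off $\Omega_i$. By Hölder's inequality, $w_i-v_i$ and $u_i-v_i$ are $o(\varepsilon)$ in $L^{1+\lambda_i}$. By Nelson's theorem their images under $\tau_i^N$ are $o(\varepsilon)$ in $L^2$. In particular, $u_i$ and $v_i$ inherit the three projection estimates in (13).

Now $\zeta_0-1=\tau_1^Nu_1+\tau_2^Nu_2+u_1\star u_2$, and $\|u_1\star u_2\|_2\le C\varepsilon^2$. Nelson's theorem and $|u_i|\le K$ give $\|\zeta_0-1\|_{2+s}\le C\varepsilon$. Since $\chi(t)\le t^2/2+|t|^{2+s}$ for $t\ge-1$,
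$$E\chi(\zeta_0-1)\le\tfrac12\|\tau_1^Nv_1+\tau_2^Nv_2\|_2^2+o(\varepsilon^2).$$

In degree $j$, consider the form $\lambda_1\|x\|^2+\lambda_2\|y\|^2-\|\tau_1^jx+\tau_2^jy\|^2$. For $j=2$ it equals $\lambda_1\lambda_2\|x-y\|^2$. For $j\ge3$ it is at least $2\lambda_1\lambda_2(\lambda_1\|x\|^2+\lambda_2\|y\|^2)$, by Cauchy–Schwarz. Also $E[\chi(u_i);\Omega_i^c]=\frac12\|v_i\|_2^2+o(\varepsilon^2)$. Together with the projection estimates, this gives
$$\sum\lambda_iE\chi(u_i)-E\chi(\zeta_0-1)\ge c\sum\big(\|v_i\|_2^2+E[\chi(u_i);\Omega_i]\big)-o(\varepsilon^2). \tag{16}$$

### 7.4 The unbounded part

Let $V=\log_+(\zeta/3)$. Since $\zeta\ge\zeta_0$ and $E(\zeta-\zeta_0)\le Eb_1+Eb_2$, convexity gives
$$E\chi(\zeta-1)-E\chi(\zeta_0-1)\le E[(\zeta-\zeta_0)(\log3+V)]\le s^2(t_1+t_2)+E[(\zeta-\zeta_0)V]. \tag{17}$$
Here $\zeta-\zeta_0=b_1\star(1+u_2)+(1+u_1)\star b_2+b_1\star b_2$. We shall use Young's inequality for $\Theta$:
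$$by\le\Theta(b)+(e^y-K)_+\qquad(b\ge0). \tag{18}$$

*Mixed terms.* The first term contributes $E[b_1V_1]$, where
$$V_1(x)=\int V(\tau_1x+\tau_2y)\,d\nu_x(y),\qquad d\nu_x=(1+u_2(y))\,1_S(\tau_1x+\tau_2y)\,d\gamma(y).$$
If $b_1(x)>0$, then $x\notin A_1$, so $\nu_x$ has mass at most $1-3s+C\varepsilon\le1-2s$. Jensen's inequality then gives
$$sV_1(x)\le(1-2s)\log(1+2KW(x)),\qquad W=\tau_1^N(e^{sV}-1).$$
Put $\alpha=1+(s^{-1}-1)/\lambda_1$, so that $s\alpha\ge(1-s)/\lambda_1>1$. Since $1-2s\le(1-s)^2$, we get
$$V_1\le(1-s)\lambda_1\,\alpha\log(1+2KW)\qquad\text{on }\{b_1>0\}.$$
By Nelson's theorem and (15),
$$EW^\alpha\le\|e^{sV}-1\|_{1/s}^\alpha\le(C\varepsilon^2)^{s\alpha}=o(\varepsilon^2).$$
Since $((1+2KW)^\alpha-K)_+\le CW^\alpha$, (18) yields
$$E[b_1V_1]\le(1-s)\lambda_1t_1+o(\varepsilon^2).$$
The second term is symmetric.

*The term $b_1\star b_2$.* Use $xV\le x\log(x/\varepsilon^4)+\varepsilon^4e^V$ with $x=b_1(\Gamma_1)b_2(\Gamma_2)$. Since $b\log b\le2\Theta(b)$ and $Ee^V\le2$, we obtain
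$$E[(b_1\star b_2)V]\le C\varepsilon^2(t_1+t_2)+o(\varepsilon^2).$$

*The means.* Let $\omega$ be a unit vector. By Cauchy–Schwarz, (18) and $\gamma(b_i>0)\le C\varepsilon^2$,
$$(E[b_i\,\omega\cdot x])^2\le4Eb_i\,\big(t_i+E[e^{(\omega\cdot x)^2/4};b_i>0]\big)\le C\varepsilon^2t_i+o(\varepsilon^2).$$
Since $P_1u_i=o(\varepsilon)$, it follows that $|\mathbb EX_i|^2\le C\varepsilon^2t_i+o(\varepsilon^2)$.

### 7.5 Conclusion

Insert these bounds, (16) and (17) into (14). The coefficient of $t_i$ is at least $s\lambda_i-s^2-C\varepsilon^2\ge s^2$. Since $b_i=0$ off $\Omega_i$ and $\chi(F-1)\ge(\sqrt F-1)^2$,
$$E[\chi(u_i);\Omega_i]+t_i=E[\chi(F_i-1);\Omega_i]\ge\tfrac14\|w_i-v_i\|_2^2 .$$
Therefore $\delta\ge c\sum\|w_i\|_2^2-o(\varepsilon^2)$, which by (13) is at least $c\varepsilon^2$ for small $\varepsilon$. ∎

## 8. Sharpness

**The factor $(p-1)(2-p)$.** Let $n=1$ and $f=1_{[0,1]\cup[2,3]}$. For $G\in\mathcal G$, the modulus $|G|$ is unimodal. Hence for $x\in[0,1]$,
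$$|1-G(x)|+|G(x+1)|+|1-G(x+2)|\ge1,$$
and so $\operatorname{dist}_p(f)\ge1/3$ for every $p$.

Parseval's identity and $\|G\|_q=A_p\|\hat G\|_p$ give $1-R(f)\le B(f)$. The choice $G=g^{1/q}$ shows $B(f)\le C(p-1)$. Moreover $R(f)$ is a smooth function of $p$ near 2 and equals 1 at $p=2$. Thus
$$1-R(f)\le C(p-1)(2-p).$$
Tensoring with a Gaussian preserves $R$. It also preserves the lower bound on the relative distance, by applying that bound on each line. So the factor is optimal in every dimension.

**The power 2.** For Theorem 1, optimality was shown in [Ch]. For Theorem 2, the function $2^{1/4}e^{-\pi(1+it)x^2}$ has deficit $\frac12\log(1+t^2)$ and distance of order $|t|$ as $t\to0$. For Theorem 3, Gaussians with variances 1 and $1+t$ have deficit $O(t^2)$ and distance of order $|t|$.

## References

[Am] B. Ammari, *Sharp quantitative stability of extremizable Brascamp–Lieb inequalities*, arXiv:2611.39551.

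[BBC] J. Bennett, N. Bez, A. Carbery, *Heat-flow monotonicity related to the Hausdorff–Young inequality*, Bull. Lond. Math. Soc. 41 (2009).

[BBN] K. Ball, F. Barthe, A. Naor, *Entropy jumps in the presence of a spectral gap*, Duke Math. J. 119 (2003).

[BCL] K. Ball, E. Carlen, E. Lieb, *Sharp uniform convexity and smoothness inequalities for trace norms*, Invent. Math. 115 (1994).

[Be] W. Beckner, *Inequalities in Fourier analysis*, Ann. of Math. 102 (1975).

[BE] G. Bianchi, H. Egnell, *A note on the Sobolev inequality*, J. Funct. Anal. 100 (1991).

[Ca] E. Carlen, *Duality and stability for functional inequalities*, Ann. Fac. Sci. Toulouse Math. 26 (2017).

[CFP] T. Courtade, M. Fathi, A. Pananjady, *Quantitative stability of the entropy power inequality*, IEEE Trans. Inform. Theory 64 (2018).

[Ch] M. Christ, *A sharpened Hausdorff–Young inequality*, arXiv:1406.1210.

[CLT] L. Chen, G. Lu, H. Tang, *Optimal stability of Hardy–Littlewood–Sobolev and Sobolev inequalities of arbitrary orders with dimension-dependent constants*, arXiv:2405.17727.

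[CS] E. Carlen, A. Soffer, *Entropy production by block variable summation and central limit theorems*, Comm. Math. Phys. 140 (1991).

[DEFFL] J. Dolbeault, M. Esteban, A. Figalli, R. Frank, M. Loss, *Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence*, Camb. J. Math. 13 (2025).

[EGK] N. El Fartass, L. Gavalakis, I. Kontoyiannis, *$L^1$ stability of the entropy power inequality in $\mathbb R^d$ without moment assumptions*, arXiv:2611.27790.

[El] R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. 23 (2013).

[EM] R. Eldan, D. Mikulincer, *Stability of the Shannon–Stam inequality via the Föllmer process*, Probab. Theory Related Fields 177 (2020).

[Fe] G. Feissner, *Hypercontractive semigroups and Sobolev's inequality*, Trans. Amer. Math. Soc. 210 (1975).

[GNO] F. Gonçalves, G. Negro, D. Oliveira e Silva, *Gaussians do not always maximize mixed-norm Strichartz inequalities for the Schrödinger equation*, arXiv:2609.11644.

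[Ja] S. Janson, *On complex hypercontractivity*, J. Funct. Anal. 151 (1997).

[Ki] D. Kim, *Instability results for the logarithmic Sobolev inequality and its application to related inequalities*, arXiv:1805.06272.

[Li] E. Lieb, *Gaussian kernels have only Gaussian maximizers*, Invent. Math. 102 (1990).

[Ne] E. Nelson, *The free Markoff field*, J. Funct. Anal. 12 (1973).

[QX] H. Qiu, X. Xiong, *Noncommutative sharp Hausdorff–Young inequalities*, arXiv:2609.10424.
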